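\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}

\title[Log Fano pairs and positive Ricci curvature]{Log Fano pairs and complete K\"ahler metrics of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

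\begin{document}

\begin{abstract}
Let $D$ be a reduced simple normal crossing divisor in a projective manifold $X$ of dimension $n\ge 2$, such that $-(K_X+D)$ is ample and $X\setminus D$ is affine. We prove that $X\setminus D$ carries a complete K\"ahler metric of positive Ricci curvature, except possibly when it is $\C\times(\C^*)^{n-1}$, which carries a flat one. For smooth $D$ this is a theorem of Tian and Yau. We put no restriction on the number of components of $D$, and the components need not be ample or nef. As a consequence, all complex semisimple Lie groups and their complex symmetric spaces admit complete K\"ahler metrics of positive Ricci curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
By Yau's solution of the Calabi conjecture \cite{Y1}, every Fano manifold has a K\"ahler metric of positive Ricci curvature. In 1978, Yau \cite{Y2} proposed extending this theory to complete metrics on the complement of a divisor $D$ in a compact manifold $X$, with $-(K_X+D)$ in the role of $-K_X$. In 1990, Tian--Yau \cite{TY} proved that if $D$ is smooth and ample, then every form in $2\pi c_1(-K_X-D)$ is the Ricci form of a complete K\"ahler metric on $X\setminus D$. This gives Ricci-flat metrics when $K_X+D$ is trivial, and metrics of positive Ricci curvature when $-(K_X+D)$ is ample. For the latter, see also Yeung \cite{Ye}.

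Divisors with normal crossings have been treated only recently, and in the Ricci-flat case. Collins--Li \cite{CL} handled anticanonical divisors with two proportional ample components. The real Monge--Amp\`ere equation that describes the geometry at infinity was solved by Collins--Tong--Yau \cite{CTY} and Collins--Firester \cite{CF}. Li--Liu \cite{LL} then handled anticanonical divisors with fewer than $\dim X$ components, all of them ample. In this paper we treat the case of positive Ricci curvature, without any positivity assumption on the individual components.

\subsection{Log Fano pairs}
\begin{defn}
A log Fano pair $(X,D)$ consists of a connected projective manifold $X$ and a reduced divisor $D=\sum_{i=1}^kD_i$, with smooth irreducible components crossing normally, such that $-(K_X+D)$ is ample.
\end{defn}

When $D$ is smooth and ample, its complement is affine. So the extension of the Tian--Yau theorem to normal crossings is the following problem.

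\begin{ques}\label{ques}
Let $(X,D)$ be a log Fano pair such that $M=X\setminus D$ is affine. Does $M$ admit a complete K\"ahler metric of positive Ricci curvature?
\end{ques}

Throughout the paper $(X,D)$ is such a pair, and $n=\dim X\ge2$. We fix defining sections $s_i$ of $D_i$ and Hermitian metrics with $|s_i|\le1$, and we set
\[
x_i=-\log|s_i|^2,\qquad x=(x_1,\dots,x_k),\qquad r=b_1(M),\qquad \alpha=\frac{n+r+1}{n}.
\]
One always has $r\le n-1$, see Section \ref{s strata}.

\subsection{Main results}
\begin{thm}\label{main thm}
Let $(X,D)$ be a log Fano pair such that $M=X\setminus D$ is affine and $b_1(M)\le n-2$. Let $\theta\in 2\pi c_1(-K_X-D)$ be a K\"ahler form and let $\varepsilon\in(0,1)$. Then there is a smooth function $u$ on $M$ such that $dd^cu$ is a complete K\"ahler metric and
\[
\Ric(dd^cu)\ge(1-\varepsilon)\theta>0 .
\]
Moreover, $C^{-1}(1+|x|)^{\alpha}\le u\le C(1+|x|)^{\alpha}$, and geodesic balls of radius $R$ about a fixed point have volume $O(R^{2n(r+1)/(n+r+1)})$.
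\end{thm}

Only one manifold in each dimension violates the condition on $b_1$. This gives the following answer to Question \ref{ques}.

\begin{thm}\label{thm all}
Let $(X,D)$ be a log Fano pair such that $M=X\setminus D$ is affine. Then $M$ admits a complete K\"ahler metric of positive Ricci curvature, or $M\cong\C\times(\C^*)^{n-1}$. In particular $M$ always admits a complete K\"ahler metric of nonnegative Ricci curvature.
\end{thm}

\begin{cor}\label{cor pn}
Let $D\subset\mathbb P^n$ be a simple normal crossing hypersurface of degree at most $n$ which is not a union of $n$ hyperplanes. Then $\mathbb P^n\setminus D$ admits a complete K\"ahler metric of positive Ricci curvature.
\end{cor}

\begin{cor}\label{cor sym}
Let $G$ be a connected complex semisimple Lie group and let $\sigma$ be a nontrivial holomorphic involution of $G$. Then $G/G^\sigma$ admits a complete K\"ahler metric of positive Ricci curvature. The same holds for every connected complex semisimple Lie group.
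\end{cor}

Bielawski \cite{Bi} prescribed the Ricci form on complex symmetric spaces, without proving completeness. Complete Ricci-flat metrics on spaces of rank two are constructed in \cite{BD} and \cite{Ng}. Corollary \ref{cor sym} uses boundary components that are not nef. For instance, one of the two components for $PGL_3$ is the exceptional divisor of a blow-up of $\mathbb P^8$.

\begin{rem}
We bound the Ricci form from below and do not prescribe it. We also do not decide whether $\C\times(\C^*)^{n-1}$ has a complete K\"ahler metric of strictly positive Ricci curvature.
\end{rem}

\subsection{Key ingredients}
The traditional approach is to solve $(dd^cu)^n=\mu_0$, where $\mu_0$ is a volume form with logarithmic poles, starting from an approximate solution at infinity. It meets two difficulties here.
\begin{enumerate}
\item The classes $\sum p_iD_i$ that occur in the generalized Calabi ansatz need not be nef, and no model metric is available near the strata of $D$.
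\item Comparison on a domain of size $T$ controls a solution only up to an error $o(T^\alpha)$. This says nothing on a fixed compact set.
\end{enumerate}

For the first difficulty, we use the freedom in the choice of the Ricci form. We replace $\mu_0$ by $\mu=e^{-\kappa G(x)}\mu_0$, where $G$ is a smoothed distance to a suitable cone of dimension $r+1$ in $\R^k$. The Ricci form of $\mu$ is still positive, and almost all the mass of $\mu$ lies near the deepest stratum of $D$. There every plurisubharmonic function is close, in measure, to a convex function of $r+1$ variables. The reason is the irreducibility of a degeneration of the Cox ring, a phenomenon found by Xu--Zhuang \cite{XZ} and Z.~Chen \cite{Ch}. Whatever the pair is, the equation at large scales becomes
\begin{equation}\label{e limit}
V_t^{\,n-r-1}\det D^2V=\mathbf 1_{\{|y|\le t\}},\qquad (t,y)\in[0,\infty)\times\R^r .
\end{equation}
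This is an equation of the type studied in \cite{CTY} and \cite{CF}.

For the second difficulty, we prove an $L^\infty$ estimate that improves itself. Suppose that a solution of a compact approximating problem has growth of order $\alpha$, with some large constant, on all scales above $R$. Then at scale $R$ it is uniformly close to a solution of (\ref{e limit}), and solutions of (\ref{e limit}) have the same growth with a universal constant. So the bound propagates down to a fixed scale. The universal bound comes from Pogorelov's estimate and needs $\alpha<2$, that is, $r\le n-2$.

\subsection{Conventions}
We write $dd^c=\sqrt{-1}\partial\bar\partial$, and psh means plurisubharmonic. For a volume form $\mu$ we put $\Ric(\mu)=-dd^c\log\mu$. The letters $c,C$ denote positive constants that do not depend on the parameters $R$ and $T$, and $a\approx b$ means $ca\le b\le Ca$. A term $O_T(1)$ is bounded for each fixed $T$. In Sections \ref{s model}--\ref{s proof} we assume $r\le n-2$ and put
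\[
d=n-r-1\ge1,\qquad\text{so that}\qquad 1<\alpha<2,\quad n(\alpha-1)=r+1 .
\]
When $r=0$, the space $\R^r$ is a point of measure one.

\subsection{Organization}
Section \ref{s back} collects background material. In Section \ref{s model} we construct the volume form $\mu$ and compare psh functions with convex functions. Section \ref{s real} is about the equation (\ref{e limit}). In Section \ref{s est} we prove the $L^\infty$ estimate and the high order estimates. Theorem \ref{main thm} is proved in Section \ref{s proof}, and its consequences in Section \ref{s app}.

\section{Background knowledge}\label{s back}

\subsection{Strata of a log Fano pair}\label{s strata}
For small $\epsilon>0$ the pair $(X,(1-\epsilon)D)$ is klt and its log anticanonical class is ample. Hence the Cox ring of $X$ is finitely generated \cite[Corollary 1.3.2]{BCHM}. By Kawamata--Viehweg vanishing and Riemann--Roch, $H^1(X,\OO_X)=0$ and numerically trivial line bundles on $X$ are trivial.

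The same vanishing theorem gives $H^1(X,\OO(-D_i-D_j))=0$ for $i\ne j$, so any two components meet. By adjunction and induction, every intersection $D_I=\bigcap_{i\in I}D_i$ is nonempty and connected, and it forms a log Fano pair with the remaining components (cf.\ \cite{Fu}). In particular $k\le n$, and
\[
Z=D_1\cap\dots\cap D_k
\]
is a Fano manifold or a point. For $\beta\in\R^k$ put $D_\beta=\sum\beta_iD_i$, and let $\mathcal U=\{\beta: D_\beta\equiv0\}$. The Gysin sequence gives $r=\dim\mathcal U\le k-1\le n-1$.

\subsection{Complex Monge--Amp\`ere equation}
Let $\omega$ be a K\"ahler form on a compact $n$-fold, and let $f>0$ be smooth with $\int f\omega^n=\int\omega^n$. By Yau \cite{Y1}, the equation
\begin{equation}\label{e yau}
(\omega+dd^c\varphi)^n=f\omega^n,\qquad \omega+dd^c\varphi>0,\qquad \sup\varphi=0
\end{equation}
has a smooth solution. By Ko{\l}odziej \cite{Ko}, $\|\varphi\|_{L^\infty}$ is bounded in terms of $\|f\|_{L^2}$. By Tian \cite{Ti}, $\int e^{-c\varphi}\omega^n\le C$ with constants independent of $f$. We need the following consequence.

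\begin{lem}\label{lem osc}
The solution of (\ref{e yau}) satisfies $|\varphi|\le C(1+\log\sup f)$.
\end{lem}
\begin{proof}
Let $0\le\vartheta\le1$ be a cut-off function which equals $1$ on $\{\varphi\le-K-1\}$ and is supported in $\{\varphi\le-K\}$. By Tian's inequality we can take $K=C(1+\log\sup f)$ so that $\|\vartheta f\|_{L^2}\le1$ and $\int\vartheta f\omega^n<\int\omega^n$. Solve (\ref{e yau}) with density $f_1=\vartheta f+a$, where $a\in(0,1]$ normalizes the mass. The solution $\varphi_1$ is uniformly bounded. At a minimum of $\varphi-\varphi_1$ we have $f\ge f_1$, so $\varphi>-K-1$ there. Hence $\varphi\ge -K-C$ everywhere.
\end{proof}

\subsection{Convex functions}
For a convex function $f$ on $\R^m$, let $\MA(f)$ be its Alexandrov measure, and put
\[
f^{\rm s}(z)=f(z)+f(-z)-2f(0).
\]
A \emph{section of height $H$} is a bounded set $\Sigma=\{f<\ell\}$, where $\ell$ is affine and $\ell(0)=f(0)+H$. Clearly
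\begin{equation}\label{e sym}
\Sigma\cap(-\Sigma)\subset\{f^{\rm s}<2H\}\subset\Sigma\cup(-\Sigma).
\end{equation}
If the graph of $f$ contains no line, then for each $H>0$ there is a section of height $H$ with barycenter $0$, see Caffarelli \cite{Ca}. We call it \emph{centered}. It satisfies $-\Sigma\subset m\Sigma$.

The following facts are standard, see \cite{Fi}. If a section satisfies $-\Sigma\subset C\Sigma$, then a linear map takes it to a set lying between $B_c$ and $B_1$, and
\begin{equation}\label{e alex}
c\,|\Sigma|\,\MA(f)(\tfrac12\Sigma)\le H^m\le C\,|\Sigma|\,\MA(f)(\Sigma).
\end{equation}
If $\Sigma\subset B_1$, Alexandrov's estimate says that
\begin{equation}\label{e alex2}
(\ell-f)^m\le C\dist(\cdot,\partial\Sigma)\,\MA(f)(\Sigma)\quad\text{on }\Sigma .
\end{equation}
We also use Pogorelov's estimate \cite{Po} in the following form.

\begin{lem}\label{lem pog}
Let $B_{a}\subset\Omega\subset B_1$ be a convex domain in $\R^m$. Let $f\in C(\overline\Omega)$ be convex, with $f|_{\partial\Omega}=0$, $f(0)=-1$ and $\MA(f)(\Omega)\le a^{-1}$. Suppose that $\partial_e\MA(f)=0$ in $\Omega$ in the sense of distributions. There are $c,C$ depending only on $a$ and $m$ such that $f^{\rm s}(e)\le C|e|^2$ if $|e|\le c$.
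\end{lem}
\begin{proof}
We may assume that $e$ points in the first coordinate direction. Exhaust $\Omega$ by smooth uniformly convex domains $\Omega_i$. On $\Omega_i$, solve the Dirichlet problem with zero boundary values whose right hand side is $1/i$ plus a mollification of $\MA(f)$. This right hand side is independent of the first variable. The solutions $f_i$ are smooth by \cite{CNS}, and they converge to $f$ by (\ref{e alex2}) and uniqueness.

Put $w=f_i+\frac12$. By (\ref{e alex2}), $|w|+|\nabla w|\le C$ on $\{w\le0\}$. Consider a maximum of $\log|w|+\log w_{11}+\frac12w_1^2$ on $\{w<0\}$. After a linear change of coordinates fixing the vector $\partial_1$, the Hessian of $w$ is diagonal there. Differentiating the equation gives
\[
\sum_j\frac{w_{1jj}}{w_{jj}}=0,\qquad \sum_j\frac{w_{11jj}}{w_{jj}}=\sum_{j,l}\frac{w_{1jl}^2}{w_{jj}w_{ll}} .
\]
At the maximum, $w_j/w=-w_{11j}/w_{11}$ for $j\neq1$. So the second derivative test yields
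\[
0\ge \frac mw-\frac{w_1^2}{w^2w_{11}}+w_{11}.
\]
Hence $|w|w_{11}\le C$ on $\{w<0\}$. By convexity $w\le-\frac14$ on a fixed ball about $0$ for large $i$, and the lemma follows.
\end{proof}

\section{The model at infinity}\label{s model}

Put $\HH=[0,\infty)\times\R^r$, and let
\[
\Gamma=\Gamma_\infty=\{(t,y)\in\HH:|y|\le t\},\qquad \Gamma_1=\Gamma\cap\{t\le1\}.
\]
Choose a smooth volume form $dV_X$ on $X$ such that $\mu_0=e^{x_1+\dots+x_k}dV_X$ satisfies $\Ric(\mu_0)=\theta$ on $M$.

\subsection{A finite map}
The goal of this subsection is the following.

\begin{prop}\label{prop finite}
There are an integer $N>0$, a finite surjective morphism
\[
\pi=(h,g):M\to\C^{d+1}\times(\C^*)^r,
\]
and an injective linear map $\iota:\R^{1+r}\to\R^k$ with $\iota(\Gamma\setminus\{0\})\subset\R^k_{>0}$, which have the following properties. For $z_0=(t_0,y_0)\in\Gamma$ put
\[
\pi_{z_0}=\big(e^{-Nt_0/2}h,\ (e^{-y_{0,a}/2}g_a)_{a}\big),\qquad Q_K(z_0)=\{|x-\iota(z_0)|\le K\}\subset M .
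\]
\begin{enumerate}
\item For each $K$, the set $\pi_{z_0}(Q_K(z_0))$ lies in a compact set independent of $z_0$.
\item There are $K_0>0$ and an open ball $\mathbb B$ such that $\pi_{z_0}^{-1}(\mathbb B)\subset Q_{K_0}(z_0)$ when $|z_0|$ is large.
\item For each $K\ge K_0$ there is $C_K$ such that, if $|z_0|\ge C_K$, then every psh function $w\le0$ on $Q_{K+1}(z_0)$ satisfies
$\int_{Q_K(z_0)}|w|\,\mu_0\le C_K\inf_{Q_K(z_0)}|w|$.
\end{enumerate}
\end{prop}

The first lemma is a form of the integrality results in \cite{XZ} and \cite{Ch}. We include a short proof for smooth pairs.

\begin{lem}\label{lem domain}
Let $L$ be a divisor on $X$, and let $f\in H^0(X,L)$ vanish on $Z$. Then $f\in\sum_is_i\,H^0(X,L-D_i)$.
\end{lem}
\begin{proof}
By Serre vanishing there are an ample divisor $A$ and a section $a\in H^0(X,A)$ with $a|_Z\ne0$, such that $af=\sum s_ia_i$ with $a_i\in H^0(X,A+L-D_i)$. Suppose that the lemma fails for $f$. Spread the data out over a finitely generated $\Z$-algebra, and reduce modulo a general maximal ideal. By cohomology and base change we get a counterexample in characteristic $p>0$. Since $Z$ is Fano or a point, we may assume that it is globally $F$-regular \cite[Theorem 1.2]{SS}. Thus, for all large $q=p^e$, there is a map $\phi_Z:F^e_*\OO_Z(A)\to\OO_Z$ with $\phi_Z(a|_Z)=1$.

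By duality for the Frobenius map, $\phi_Z$ is a section of $(1-q)K_Z-A|_Z$. Since $-(K_X+D)$ is ample and restricts to $-K_Z$, for large $e$ it extends to a section of $(1-q)(K_X+D)-A$. Such a section is a map
\[
\phi:F^e_*\OO_X\big(A+(q-1)D\big)\to\OO_X .
\]
We have $A-D_i\le A+(q-1)D-qD_i$, so $\phi$ sends $F^e_*\OO_X(A-D_i)$ into $\OO_X(-D_i)$. By adjunction, the map that it induces on $Z$ is $\phi_Z$. So the constant $\phi(a)$ equals $1$. After twisting by $L$ we get
\[
f=\phi(af^q)=\sum_i\phi(s_ia_if^{q-1})\in\sum_is_i\,H^0(X,L-D_i),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop finite}]
Let $\mathcal Y\to X$ be the $(\C^*)^k$-bundle of tuples $(\zeta_1,\dots,\zeta_k)$ of nonzero vectors $\zeta_i\in\OO(-D_i)$. Its ring of regular functions is
\[
\mathcal R=\bigoplus_{\beta\in\Z^k}\mathcal R_\beta,\qquad \mathcal R_\beta=H^0(X,D_\beta).
\]
This ring is normal and finitely generated. The $s_i$ define a submersion $\tilde s:\mathcal Y\to\C^k$. Its fiber over $0$ is $\mathcal Y_Z=\mathcal Y|_Z$, which is connected of dimension $n$. Its fiber over $\lambda\in(\C^*)^k$ is a copy of $M$, on which
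\begin{equation}\label{e zeta}
\log|\zeta_i|^2=x_i+\log|\lambda_i|^2 .
\end{equation}
Since $M$ is affine, the map $j:\mathcal Y\to\Spec\mathcal R$ is an isomorphism over $(\C^*)^k$. By Lemma \ref{lem domain}, the ring $\overline{\mathcal R}=\mathcal R/(s_1,\dots,s_k)$ embeds in $\OO(\mathcal Y_Z)$. So it is a domain of dimension at most $n$.

\emph{Step 1. The map $\iota$.} The weights $\beta$ with $\mathcal R_\beta\ne0$ span a rational polyhedral cone $E$ with $E\cap(-E)=\mathcal U$. Choose $v\in\Z^k$ which vanishes on $\mathcal U$ and is positive on $E\setminus\mathcal U$. Then all $v_i>0$. Let $\beta^1,\dots,\beta^r$ be a basis of $\mathcal U\cap\Z^k$, let $\tilde g_a\in\mathcal R_{\beta^a}$ be units, and choose $w_b\in\Z^k$ with $\beta^a\cdot w_b=\delta_{ab}$. Put $\iota(t,y)=tv+\sum y_aw_a$. This map is injective. After replacing $v$ by a large multiple, it sends $\Gamma\setminus\{0\}$ into $\R^k_{>0}$.

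\emph{Step 2. The map $\pi$.} Grade $\mathcal R$ by $\beta\cdot v\ge0$. The part of degree zero is $\C[\tilde g_1^{\pm1},\dots,\tilde g_r^{\pm1}]$. Let $\overline{\mathcal R}'\subset\overline{\mathcal R}$ be the sum of the weight spaces with $\beta\cdot w_a=0$ for all $a$. Then $\overline{\mathcal R}=\overline{\mathcal R}'\otimes\C[\tilde g^{\pm1}]$, and $\overline{\mathcal R}'$ is a finitely generated graded algebra with $\C$ in degree zero. Choose a homogeneous system of parameters of $\overline{\mathcal R}'$, all of one degree $N$. Lift it to a tuple $\tilde h$ in $\mathcal R$ which involves only weights with $\beta\cdot v=N$ and $\beta\cdot w_a=0$. By the graded Nakayama lemma,
\[
\tilde\pi=(\tilde s,\tilde h,\tilde g):\Spec\mathcal R\to\C^k\times\C^{\dim\overline{\mathcal R}-r}\times(\C^*)^r
\]
is finite. Let $\pi=(h,g)$ be its restriction to the fiber over $\lambda=(1,\dots,1)$. Finiteness of $\pi$ forces $\dim\overline{\mathcal R}=n$. So $h$ has $d+1$ components and $\pi$ is surjective.

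\emph{Step 3. The three properties.} Take $\lambda_i=e^{-\iota(z_0)_i/2}$, which tends to $0$ as $z_0\to\infty$ in $\Gamma$. By the choice of weights, $(\tilde h,\tilde g)$ restricts to $\pi_{z_0}$ on the fiber over $\lambda$. By (\ref{e zeta}), $Q_K(z_0)$ is the intersection of this fiber with the compact set
\[
\mathcal K_K=\{|(\log|\zeta_i|^2)_i|\le K\}\subset\mathcal Y .
\]
This proves (1).

The map $\mathcal Y_Z\to\Spec\overline{\mathcal R}$ is dominant between varieties of dimension $n$. So the open set $\mathcal Y'$ where $j$ is quasi-finite meets $\mathcal Y_Z$. By Zariski's main theorem, $j|_{\mathcal Y'}$ is an open immersion. Since $\Spec\overline{\mathcal R}$ is irreducible, its part outside $j(\mathcal Y')$ has dimension less than $n$. Hence $\tilde\pi^{-1}(0,b)\subset j(\mathcal Y')$ for general $b$. As $\tilde\pi$ is proper, the preimage of a small closed neighborhood of $(0,b)$ is a compact subset of $j(\mathcal Y')$. This proves (2).

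The set $\mathcal K_K\cap\mathcal Y_Z$ is compact and connected. Choose finitely many holomorphic charts $B_3\times\{|\lambda|<\epsilon\}$ inside $\mathcal K_{K+1}$, in which $\tilde s$ is the projection, such that the balls $B_1\times\{0\}$ cover this set and each of them meets it. For small $\lambda$ the balls $B_1\times\{\lambda\}$ cover $Q_K(z_0)$, and they are linked by overlaps of volume bounded below. In local coordinates with $D_i=\{z_i=0\}$ we have $dz_i/z_i=-d\zeta_i/\zeta_i$ on each fiber. So $\mu_0$ has bounded density in these charts. The mean value inequality gives $\int_{B_1}|w|\le C\inf_{B_1}|w|$ in each chart. Chaining these inequalities proves (3).
\end{proof}

\subsection{Profiles of psh functions}
Define a proper map
\[
z=(t,y):M\to\HH,\qquad t=\tfrac1N\log^+|h|^2,\qquad y_a=\log|g_a|^2 .
\]
The function $t$ is psh, and the $y_a$ are pluriharmonic.

The normalization of $\mathbb P^{d+1}\times(\mathbb P^1)^r$ in the function field of $M$ is a compactification of $M$ whose boundary is the support of an effective ample divisor. Blowing up inside the boundary, we get a smooth compactification $X'$ with the same property, which has normal crossing boundary and dominates $X$. So there is a function $\rho\ge1$ on $M$, with logarithmic poles along the whole boundary, such that
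\begin{equation}\label{e rho}
\omega=dd^c\rho\ \text{ is a K\"ahler form on }X',\qquad \rho\approx1+|x|\approx1+|z| .
\end{equation}

For a function $V$ on $\HH$, put $\hat V(\xi,y)=V(|\xi|,y)$ on $\R^{d+1}\times\R^r=\R^n$. We call $V$ \emph{admissible} if $\hat V$ is convex, that is, if $V$ is convex and nondecreasing in $t$. Then $V(z)$ is psh on $M$. Let $\gamma_d$ be the area of the unit sphere in $\R^{d+1}$, and let $\mathcal M(V)$ be the push-forward of $\gamma_d^{-1}\MA(\hat V)$ to $\HH$. If $\hat V$ is smooth, then $\mathcal M(V)=V_t^d\det D^2V\,dt\,dy$.

There is $c_0>0$ such that, for every admissible $V$,
\begin{equation}\label{e trop}
z_*\big(dd^cV(z)\big)^n=c_0\,\mathcal M(V).
\end{equation}
Indeed, suppose that $\hat V$ is smooth. Then $V(z)$ is $C^{1,1}$, and it depends only on $y$ where $t=0$. Where $t>0$, we compute on $\C^{d+1}\times(\C^*)^r$ using $(dd^ct)^{d+1}=0$, and multiply by $\deg\pi$. The general case follows by mollifying $\hat V$ and using the continuity theorem of Bedford--Taylor \cite{BT}.

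\begin{defn}
The profile of a continuous psh function $u$ on $M$ is
\[
U(t_0,y_0)=\max\{u(m): t(m)\le t_0,\ y(m)=y_0\},\qquad (t_0,y_0)\in\HH .
\]
\end{defn}
Clearly $u\le U(z)$. The maximum of $u$ over the fibers of $\pi$ is psh, and so is its maximum over the orbits of $\mathrm U(d+1)\times(S^1)^r$. Therefore $U$ is admissible.

\begin{lem}\label{lem cont}
Let $R_j\to\infty$, let $u_j$ be continuous psh functions, and let $V$ be admissible. Suppose that $R_j^{-\alpha}u_j-V(z/R_j)\to0$ uniformly on $\{|z|\le KR_j\}$ for each $K$. Then for all $\phi\in C_c(\HH)$,
\[
R_j^{-(r+1)}\int_M\phi(z/R_j)\,(dd^cu_j)^n\to c_0\int_\HH\phi\,\mathcal M(V).
\]
\end{lem}
\begin{proof}
It suffices to treat smooth $\phi$ that are independent of $t$ near $t=0$. Write $R=R_j$, $w=R^{-\alpha}u_j$, $w'=V(z/R)$ and $q=|z/R|^2$. The functions $C|z|^2\pm\phi$ are admissible, so $\pm dd^c\phi(z/R)\le C\,dd^cq$. By (\ref{e trop}), $(dd^cq)^n$ has mass $O(R^{-n})$ on $\{|z|\le KR\}$. We integrate by parts repeatedly against cut-off functions of the above type. This gives the same bound for every product of $n$ factors chosen from $dd^cq$, $dd^cw$ and $dd^cw'$. Hence
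\begin{align*}
&\int\phi(z/R)\big((dd^cw)^n-(dd^cw')^n\big)\\
&\qquad=\sum_{i=0}^{n-1}\int(w-w')\,dd^c\phi(z/R)\wedge(dd^cw)^i\wedge(dd^cw')^{n-1-i}=o(R^{-n}).
\end{align*}
By (\ref{e trop}), $\int\phi(z/R)(dd^cw')^n=c_0R^{-n}\int\phi\,\mathcal M(V)$. Since $n\alpha-n=r+1$, the lemma follows.
\end{proof}

\subsection{The volume form}
Let $G$ be a mollification of the convex function $\dist(\cdot,\iota(\Gamma))$ on $\R^k$. It is smooth, convex and $1$-Lipschitz. The forms $dd^cx_i$ extend smoothly to $X$, so $dd^cG(x)\ge-C\theta$. We fix $\kappa>0$ so small that
\begin{equation}\label{e mu}
\mu=c_1e^{-\kappa G(x)}\mu_0\qquad\text{satisfies}\qquad\Ric(\mu)\ge(1-\varepsilon)\theta .
\end{equation}
The constant $c_1>0$ is chosen below. Define $z^\flat=(t^\flat,y^\flat):M\to\R^{1+r}$ so that $\iota(z^\flat)$ is the orthogonal projection of $x$ to the image of $\iota$.

In coordinates adapted to $D$ one sees two things. The measure $x_*\mu_0$ has bounded mass on unit cubes. Its translates by $-x_0$ converge weakly to a positive multiple of Lebesgue measure as $\min_ix_{0,i}\to\infty$. The first fact gives
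\begin{equation}\label{e tail}
\mu\big(\{\rho\le R,\ \dist(x,\iota(\Gamma))\ge K\}\big)\le Ce^{-cK}R^{r+1},\qquad K\ge0,\ R\ge1 .
\end{equation}
Over the points of $\Gamma$ far from $\partial\Gamma$, the function $G$ depends only on the component of $x$ normal to the image of $\iota$. So the second fact shows that, for a suitable $c_1$,
\begin{equation}\label{e marg}
\lim_{R\to\infty}R^{-(r+1)}\int_M\phi(z^\flat/R)\,\mu=c_0\int_\Gamma\phi\,dt\,dy,\qquad\phi\in C_c(\R^{1+r}).
\end{equation}

\begin{prop}\label{prop harnack}
There is $C_1$, with $|z|\le C_1\rho$, such that for each $\eta>0$ the following hold for some $\lambda=\lambda(\eta)$ and all $R\ge\lambda$.
\begin{enumerate}
\item $\mu(\{\rho\le R,\ |z-z^\flat|\ge\lambda\})\le\eta R^{r+1}$.
\item Let $u$ be a continuous psh function whose profile $U$ is $\Lambda$-Lipschitz on $\{|z|\le C_1R\}$, where $\Lambda>0$. Then
\[
\mu(\{\rho\le R,\ u\le U(z)-\lambda\Lambda\})\le\eta R^{r+1}.
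\]
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{e tail}) we can fix $K\ge K_0$ so that, for large $R$, the sets $Q_K(z_0)$ with $z_0\in\Gamma\cap\Z^{1+r}$ and $|z_0|\le CR$ cover $\{\rho\le R\}$ up to measure $\eta R^{r+1}/4$. Here $C$ does not depend on $K$, and we take $C_1\ge2C$. We discard the boundedly many $z_0$ that are too small for Proposition \ref{prop finite}. They also contribute at most $\eta R^{r+1}/4$ when $R$ is large.

Fix one of the remaining $z_0$, and put
\[
u^\sharp(b)=\Lambda^{-1}\Big(\max_{\pi_{z_0}^{-1}(b)}u-U(z_0)\Big),\qquad b\in\C^{d+1}\times(\C^*)^r .
\]
This function is psh. It is bounded above on each fixed compact set, uniformly for large $R$. It vanishes at some point of $\{|h|\le1,\ |g_a|=1\}$. By compactness of psh functions, $\sup_{\mathbb B}u^\sharp\ge-C$. So Proposition \ref{prop finite}(2) gives
\[
\sup_{Q_K(z_0)}u\ge U(z_0)-C\Lambda .
\]
Proposition \ref{prop finite}(1) and the monotonicity of $U$ in $t$ give
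\[
u\le U(z)\le U(z_0)+C_K\Lambda\quad\text{on }Q_{K+1}(z_0).
\]
Now Proposition \ref{prop finite}(3) yields, with a larger $C_K$,
\begin{equation}\label{e l1}
\int_{Q_K(z_0)}\big(|u-U(z_0)|+|u-U(z)|\big)\,\mu\le C_K\Lambda .
\end{equation}
We sum over the $O(R^{r+1})$ points $z_0$ and use Chebyshev's inequality. This proves (2). For (1), apply (\ref{e l1}) to $u=t$ and $u=y_a$, and note that $|z^\flat-z_0|\le CK$ on $Q_K(z_0)$.
\end{proof}

\section{The real Monge--Amp\`ere equation}\label{s real}

The main result of this section is the following proposition. Related roundness results for optimal transport between cones were proved by Collins--Tong \cite{CT} with a monotonicity formula. We need uniform constants, and we argue directly from Lemma \ref{lem pog}. Tangential Pogorelov estimates were used for such equations by Jhaveri--Savin \cite{JS}. Put
\[
P=\overline{B_1}\times[-1,1]^r\subset\R^{d+1}\times\R^r .
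\]

\begin{prop}\label{prop real}
Let $V\ge0$ be admissible, with $V(0)=0$.
\begin{enumerate}
\item[(a)] Suppose that $\mathcal M(V)=\mathbf 1_\Gamma\,dt\,dy$, and that $V/|z|^\alpha$ lies between two positive constants for $|z|\ge1$. Then $A_1^{-1}|z|^\alpha\le V\le A_1|z|^\alpha$ on $\HH$, where $A_1$ depends only on $n$ and $r$.
\item[(b)] Suppose that $\mathcal M(V)=\mathbf 1_{\Gamma_1}\,dt\,dy$, that $V$ is even in $y$, and that $\partial\hat V(\R^n)$ has closure $s_0P$ for some $s_0>0$. Then there is $A_2$ such that $A_2^{-1}|z|^\alpha\le V\le A_2|z|^\alpha$ for $|z|\le1$.
\end{enumerate}
\end{prop}

We treat both cases together. In case (a) put $\varrho=\infty$ and $P'=\R^n$; constants depend only on $n$ and $r$. In case (b) put $\varrho=1$ and $P'=s_0P$; constants may depend on $V$. In both cases $P'$ is the closure of $\partial\hat V(\R^n)$, and
\[
\MA(\hat V)=\nu:=|\xi|^{-d}\,\mathbf 1_{\{|y|\le|\xi|\le\varrho\}}\,d\xi\,dy .
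\]
For $p=(p_0,q)\in\R^{1+r}$ define
\[
V^*(p)=\sup_{z\in\Gamma_\varrho}\big(p\cdot z-V(z)\big).
\]
This is a finite convex function with $V^*\ge0=V^*(0)$.

\begin{lem}\label{lem dual}
The Legendre transform of $\hat V$ equals $V^*(|\eta|,q)$ at $(\eta,q)\in P'$, and it is $+\infty$ outside $P'$. Moreover $\MA(V^*)\le(p_0)_+^d\,dp$.
\end{lem}
\begin{proof}
The image under $\partial\hat V$ of the complement of $\operatorname{supp}\nu$ is a null set. So for almost every point of $P'$, the supremum defining the Legendre transform is attained on $\operatorname{supp}\nu$. This gives the first claim almost everywhere, and then everywhere by convexity and lower semicontinuity.

Since $\Gamma_\varrho$ is convex, each $z\in\partial V^*(p)$ lies in $\Gamma_\varrho$ and attains the supremum in $V^*(p)$. Almost every point of $\Gamma_\varrho$ is an interior point where $V$ is differentiable, and at such a $z$ we get $\nabla V(z)=p$. So for a Borel set $F$,
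\[
|\partial V^*(F)|\le|\{z\in\Gamma_\varrho:\nabla V(z)\in F\}|\le\gamma_d^{-1}\big|\{(\eta,q):(|\eta|,q)\in F\}\big|=\int_F(p_0)_+^d\,dp .
\]
The second inequality is the equation $\MA(\hat V)=\nu$.
\end{proof}

\begin{lem}\label{lem section}
Let $H>0$, with $H\le1$ in case (b). Then $\hat V$ has a section $\Sigma=\{\hat V<H+q\cdot y\}$ with the following properties. If $\Sigma_0=\{y:(0,y)\in\Sigma\}$ and $L=\sup_\Sigma|\xi|$, then
\[
-\Sigma\subset C\Sigma,\qquad c\,(B_L\times\Sigma_0)\subset\Sigma\subset B_L\times\Sigma_0,
\]
\[
\nu(\Sigma)\approx L|\Sigma_0|,\qquad|\Sigma|\,\nu(\Sigma)\approx H^n,\qquad L\ge cH^{1/\alpha}.
\]
\end{lem}
\begin{proof}
In case (a), choose $q$ so that $\Sigma_0$ is a centered section of $V(0,\cdot)$. In case (b), take $q=0$. Then $\Sigma$ is bounded and $-\Sigma_0\subset n\Sigma_0$. If $(\xi,y)\in\Sigma$, then $y\in\Sigma_0$ and $(0,-y/n)\in\Sigma$, so $(\xi/(n+1),0)\in\Sigma$. This gives the first line.

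We claim that $|y|\le L$ on $\Sigma_0$. Let $y=|y|e\in\Sigma_0$ with $|e|=1$, and let $e_0\in\R^{d+1}$ be a unit vector. Suppose that $a\ge0$ and $(ae_0,q)\in P'$. Then $(0,q+ae)\in P'$. Also $V^*(0,q+ae)\le V^*(a,q)$, because $|y|\le t$ on $\Gamma$. By Lemma \ref{lem dual},
\[
H>V(0,y)-q\cdot y\ge\sup_a\big(a|y|-V^*(a,q)\big)=\min_{y'}\big(V(|y|,y')-q\cdot y'\big).
\]
The last equality is Legendre duality for the even convex function $t\mapsto\min_{y'}(V(|t|,y')-q\cdot y')$. So $\Sigma$ contains a point with $|\xi|=|y|$, which proves the claim.

By the claim, $\Sigma\cap\operatorname{supp}\nu$ contains $\{c'L\le|\xi|\le2c'L\}\times c'\Sigma_0$ for a small $c'$. In case (b) we use here that $L\le C$. Hence $\nu(\Sigma)\approx L|\Sigma_0|$. By scaling, $\nu(\Sigma)\le2^{r+1}\nu(\frac12\Sigma)$. So (\ref{e alex}) gives
\[
H^n\approx|\Sigma|\,\nu(\Sigma)\approx L^{d+2}|\Sigma_0|^2\le CL^{d+2+2r}=CL^{n\alpha}.\qedhere
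\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop real}]
In case (b) it suffices, by convexity, to prove the bounds for small $|z|$.

\emph{Step 1. The upper bound.} Lemma \ref{lem section} gives $V(t,0)\le Ct^\alpha$. Since $V$ is convex and $\hat V\le\hat V^{\rm s}$, it remains to show that $\hat V^{\rm s}(0,y)\le C|y|^\alpha$.

Suppose that this fails. For each solution, the ratio $\hat V^{\rm s}(0,y)/|y|^\alpha$ is bounded outside every neighborhood of $0$. So there are solutions $V_j$, points $y_j\neq0$ and numbers $a_j\to\infty$ with
\begin{equation}\label{e record}
\hat V_j^{\rm s}(0,y_j)=a_j|y_j|^\alpha,\qquad\hat V_j^{\rm s}(0,y)\le2a_j|y|^\alpha\ \text{ for }|y|\ge|y_j| .
\end{equation}
In case (b), $V_j=V$, and both $y_j$ and $a_j|y_j|^\alpha$ tend to $0$.

Fix a large number $K$. Let $\Sigma_j=\{\hat V_j<\ell_j\}$ be the section of height $H_j=Ka_j|y_j|^\alpha$ from Lemma \ref{lem section}. Then $|y_j|/L_j\le Ca_j^{-1/\alpha}\to0$. For $|s|\le1$, the difference between $\nu$ and its translate by $(0,sy_j)$ has total variation on $\Sigma_j$ at most
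\begin{equation}\label{e transl}
\gamma_d\,|y_j|\,|\Sigma_{j,0}|=o\big(\nu(\Sigma_j)\big).
\end{equation}

Choose linear maps $\mathsf A_j$ with $B_c\subset\mathsf A_j\Sigma_j\subset B_1$, and put
\[
f_j=H_j^{-1}(\hat V_j-\ell_j)\circ\mathsf A_j^{-1},\qquad e_j=\mathsf A_j(0,y_j).
\]
By (\ref{e sym}) and (\ref{e record}), $|e_j|\le K^{-1/\alpha}$ and $f_j^{\rm s}(e_j)=K^{-1}$. By Lemma \ref{lem section}, $\MA(f_j)(\mathsf A_j\Sigma_j)\le C$. Using (\ref{e alex2}) we pass to a limit $(\Omega,f,e)$. By (\ref{e transl}), $\partial_e\MA(f)=0$. Lemma \ref{lem pog} applies with constants independent of $K$, and gives
\[
K^{-1}=f^{\rm s}(e)\le CK^{-2/\alpha}.
\]
Since $\alpha<2$, this is false for large $K$.

\emph{Step 2. The lower bound.} Let $\alpha'=\frac{\alpha}{\alpha-1}=\frac{d+2r+2}{r+1}$. In case (b), the quantities $p$, $b$ and $z$ below are taken small. By Step 1 and Lemma \ref{lem dual}, $V^*(p)\ge c|p|^{\alpha'}$ when $p_0\ge0$. As $V^*\ge0$, we get $(V^*)^{\rm s}(p)\ge c|p|^{\alpha'}$ for either sign of $p_0$. In particular the graph of $V^*$ contains no line.

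Let $\Sigma^*$ be a centered section of $V^*$ of height $b^{\alpha'}$. By (\ref{e sym}), $\Sigma^*\subset B_{Cb}$. By (\ref{e alex}) and Lemma \ref{lem dual},
\[
b^{d+2r+2}\le C\,|\Sigma^*|\,\MA(V^*)(\Sigma^*)\le Cb^d|\Sigma^*|^2 .
\]
So $|\Sigma^*|\ge cb^{r+1}$. A convex subset of $B_{Cb}$ with this volume and with barycenter $0$ contains $B_{cb}$. By (\ref{e sym}) again, $V^*(p)\le(V^*)^{\rm s}(p)\le C|p|^{\alpha'}$. Taking Legendre transforms gives $V\ge c|z|^\alpha$.
\end{proof}

\section{A priori estimates}\label{s est}

\subsection{The approximating equations}
\begin{lem}\label{lem muT}
For large $T$ there are a smooth positive volume form $\mu_T$ on $X'$ and a smooth psh function $\psi_T$ on $M$ such that:
\begin{enumerate}
\item $\mu_T=\mu$ on $\{t^\flat\le T-1,\ \rho\le cT^2\}$;
\item $\mu_T\le e^{-(t^\flat-T)_+}\mu+e^{-T}\omega^n$;
\item $\Ric(\mu_T)\ge-dd^c\psi_T$ and $0\le\psi_T\le C\rho$.
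\end{enumerate}
\end{lem}
\begin{proof}
Let $\rmax$ be a regularized maximum. Thus it is smooth, convex and nondecreasing, it lies between $\max$ and $\max+1$, and it equals $\max$ when its arguments differ by at least $1$. Define $F$ by $e^F\omega^n=e^{-\rmax(t^\flat-T,0)}\mu$. There is $K$, independent of $T$, with $|F|\le(K-1)\rho$. Also $-dd^cF\ge-C\omega$. Put
\[
\psi^+=\rmax(-K\rho,\,-T^2-T-2),\qquad\psi^-=\rmax(-F-K\rho,\,-T^2),
\]
and $\mu_T=e^{\psi^+-\psi^-}\omega^n$. Both $\psi^\pm$ are constant near $X'\setminus M$, and $dd^c\psi^\pm\ge-C\omega$. Property (1) is clear. Where $K\rho\le T^2+T+1$ we have $\psi^+-\psi^-\le F$, and elsewhere $\psi^+-\psi^-\le-T$. This gives (2). For (3), take $\psi_T=\psi^++C\rho$.
\end{proof}

By (2), $\mu_T\le e^{C\rho}\omega^n$. Since $\kappa G(x)+(t^\flat-T)_+\ge c|x|-CT$, there is $C_2\ge1$ such that
\begin{equation}\label{e far}
\mu_T(\{\rho\ge R\})\le e^{-cR}\qquad\text{for }R\ge C_2T .
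\end{equation}
Suppose that $R\to\infty$ and $T/R\to\varrho\in\{1,\infty\}$. Then (\ref{e marg}), Proposition \ref{prop harnack}(1) and Lemma \ref{lem muT} give
\begin{equation}\label{e margT}
R^{-(r+1)}\int_M\phi(z/R)\,\mu_T\to c_0\int_{\Gamma_\varrho}\phi\,dt\,dy,\qquad\phi\in C_c(\HH).
\end{equation}
Together with (\ref{e far}), this shows that $T^{-(r+1)}\mu_T(X')\to c_0|\Gamma_1|$.

Put
\[
\Phi=\tfrac1N\log(1+|h|^2)+\sum_a\log(|g_a|^2+|g_a|^{-2})=t+\sum_a|y_a|+O(1).
\]
The form $dd^c\Phi$ is smooth and semipositive on $X'$. As a function of $(\frac1N\log|h|^2,y)$, the function $\Phi$ is strictly convex with gradient image $(0,1)\times(-1,1)^r$. So the computation behind (\ref{e trop}) gives $\int(dd^c\Phi)^n=c_0|P|/\gamma_d$. Define $S=S(T)>0$ by $\int_{X'}(S\,dd^c\Phi+\omega)^n=\mu_T(X')$. Then
\begin{equation}\label{e S}
S/T^{\alpha-1}\to s_0,\qquad\text{where}\quad|s_0P|=\gamma_d|\Gamma_1| .
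\end{equation}

By Yau's theorem there is $\varphi_T\in C^\infty(X')$ such that
\begin{equation}\label{e path}
u_T=S\Phi+\rho+\varphi_T\quad\text{solves}\quad(dd^cu_T)^n=\mu_T,
\end{equation}
and $\omega_T=dd^cu_T$ extends to a K\"ahler form on $X'$. Let $U_T$ be the profile of $u_T$. Note that $|\xi|+\sum|y_a|$ is the support function of $P$. So (\ref{e rho}) and (\ref{e path}) give
\begin{equation}\label{e growth}
U_T(z)-u_T\le C\rho+O_T(1),\qquad\partial\hat U_T(\R^n)\subset SP+B_C .
\end{equation}

\subsection{$L^\infty$ estimate}
The main estimate of the paper is the following.

\begin{prop}\label{prop linfty}
For large $T$ there is an affine function $\ell_T$ on $\R^r$ such that
\[
c\,\rho\,\min(\rho,T)^{\alpha-1}-C\le u_T-\ell_T(y)\le C\rho^\alpha\qquad\text{on }M .
\]
\end{prop}

We first upgrade Proposition \ref{prop harnack} to a pointwise bound. As in Guo--Phong--Tong \cite{GPT}, we compare with solutions of auxiliary Monge--Amp\`ere equations. We use one for each dyadic scale.

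\begin{lem}\label{lem aux}
There is $C_4$ with the following property. Let $R\ge1$ and $b\ge e^{-R}$. Let $E\subset\{\rho\le2R\}$ be compact, with $\mu_T(E)\le b^n$. Then there is a smooth psh function $\chi$ on $M$ such that
\[
(dd^c\chi)^n>\mu_T\ \text{ on }E,\qquad|\chi|\le C_4\,b\,(\rho+R)\ \text{ on }M .
\]
\end{lem}
\begin{proof}
Choose a cut-off function $\vartheta$, equal to $1$ on $E$ and supported in $\{\rho\le3R\}$, with $\int\vartheta\mu_T\le2b^n$. Solve (\ref{e yau}) on $X'$ with $f\omega^n=a(b^{-n}\vartheta\mu_T+\omega^n)$, where $a\approx1$ normalizes the mass. Since $f\le e^{CR}$, Lemma \ref{lem osc} gives $|\varphi|\le CR$. Take $\chi=a^{-1/n}b(\rho+\varphi)$.
\end{proof}

Put $C_3=4C_1C_2$.

\begin{lem}\label{lem improve}
For $A\ge1$ and $\delta\in(0,1)$ there is $R_0$ with the following property. Let $R_0\le R\le T$, and let $\ell$ be affine on $\R^r$ with $|\nabla\ell|\le S/2$. Put $u=u_T-\ell(y)$ and $U=U_T-\ell$, and suppose that
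\begin{equation}\label{e hyp}
A^{-1}|z|^\alpha-AR^\alpha\le U\le A(|z|^\alpha+R^\alpha)\qquad\text{for }|z|\le C_3T .
\end{equation}
Then $u\ge(1-\delta)U(z)-2A\delta R^\alpha$ on $M$.
\end{lem}
\begin{proof}
Let $\psi=(1-\delta)U(z)-2A\delta R^\alpha$, which is psh. Let $\eta>0$ be small, depending on $A$ and $\delta$. We choose $R_0$ after $\eta$. Put $R_j=2^jR$ and
\[
M_0=\{\rho\le2R\},\qquad M_j=\{R_j\le\rho\le2R_j\}\quad(j\ge1).
\]
Call $j$ \emph{inner} if $R_j\le C_2T$.

\emph{Step 1. Exceptional sets.} Let $j$ be inner. By (\ref{e hyp}) and convexity, $U$ is $CAR_j^{\alpha-1}$-Lipschitz on $\{|z|\le2C_1R_j\}$. By Proposition \ref{prop harnack} and Lemma \ref{lem muT}(2), there is $\lambda=\lambda(\eta,A)$ such that
\[
E_j=M_j\cap\{u\le U(z)-\lambda R_j^{\alpha-1}\}
\]
satisfies $\mu_T(E_j)\le b_j^n$, where $b_j=\eta R_j^{\alpha-1}$. If $j$ is not inner, put $E_j=M_j$. By (\ref{e far}), the same bound then holds with $b_j=e^{-cR_j}$, where $c\le1$.

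\emph{Step 2. The barrier.} Let $\tilde\chi_j$ be given by Lemma \ref{lem aux} for $(R_j,b_j,E_j)$. Put
\begin{align*}
\chi_0&=\tilde\chi_0+C_4b_0(\rho+R),\\
\chi_j&=\max\big\{0,\ \tilde\chi_j+6C_4b_j(\rho-R_j/2)\big\}\qquad(j\ge1).
\end{align*}
These functions are psh and nonnegative. For $j\ge1$, the function $\chi_j$ vanishes on $\{\rho\le R_j/4\}$ and is positive on $\{\rho\ge R_j\}$. So each $\chi_j$ is smooth near $M_j$, and $(dd^c\chi_j)^n>\mu_T$ on $E_j$. The sum $\chi=\sum_j\chi_j$ is locally finite. Summing a geometric series gives
\begin{equation}\label{e chi}
0\le\chi\le C\eta\,(\rho+R)\min(\rho+R,T)^{\alpha-1}+C\rho .
\end{equation}

\emph{Step 3. Maximum principle.} Since $|\nabla\ell|\le S/2$, we have $u\ge cS\rho-O_T(1)$. By (\ref{e growth}) and (\ref{e chi}),
\[
u-\psi-\chi\ge\big(c\delta S-C\eta T^{\alpha-1}-C\big)\rho-O_T(1).
\]
By (\ref{e S}) the coefficient of $\rho$ is positive, if $\eta$ is small and $R_0$ is large. So $u-\psi-\chi$ attains its minimum at a point $m$ of some $M_j$. There the smooth function $u-\chi_j$ touches a psh function from above. Hence $dd^cu\ge dd^c\chi_j$ at $m$, and therefore $m\notin E_j$. So $j$ is inner, and $u>U(z)-\lambda R_j^{\alpha-1}$ at $m$.

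By (\ref{e hyp}), $U(z)-\psi\ge c\delta A^{-1}(\rho+R)^\alpha$ at $m$. So the minimum is at least
\[
\big(c\delta A^{-1}-C\eta\big)(\rho+R)^\alpha-\lambda(\rho+R)^{\alpha-1}-C\rho,
\]
evaluated at $m$. This is positive if $\eta$ is small and $R_0$ is large. Thus $u\ge\psi+\chi\ge\psi$.
\end{proof}

\begin{lem}\label{lem limit}
Suppose that the hypotheses of Lemma \ref{lem improve} hold with a fixed $A$, along a sequence on which $R\to\infty$ and $T/R\to\varrho\in\{1,\infty\}$. Then a subsequence of $R^{-\alpha}U(R\,\cdot)$ converges locally uniformly on $\HH$ to an admissible $V$ with $\mathcal M(V)=\mathbf 1_{\Gamma_\varrho}\,dt\,dy$.
\end{lem}
\begin{proof}
The rescaled functions are locally bounded, by (\ref{e hyp}) and, when $\varrho=1$, by (\ref{e growth}). So a subsequence converges. For each $\delta$, Lemma \ref{lem improve} eventually gives
\[
0\le U(z)-u\le\delta\big(U(z)+2AR^\alpha\big).
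\]
Hence Lemma \ref{lem cont} applies, and (\ref{e margT}) identifies $\mathcal M(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop linfty}]
\emph{Step 1. The scale $T$.} By (\ref{e S}) and (\ref{e growth}), condition (\ref{e hyp}) holds with $R=T$, $\ell=U_T(0)$ and a fixed constant. Let $V_0$ be a limit given by Lemma \ref{lem limit}. Then $V_0(0)=0$ and $\partial\hat V_0(\R^n)\subset s_0P$. The total mass of $\MA(\hat V_0)$ is $\gamma_d|\Gamma_1|=|s_0P|$. So $\partial\hat V_0(\R^n)$ has full measure in $s_0P$, and the gradient of the Legendre transform of $\hat V_0$ pushes Lebesgue measure on $s_0P$ forward to $\MA(\hat V_0)$.

A gradient of a convex function with this property is unique \cite{Mc}. Hence $V_0$ does not depend on the subsequence, and it is even in $y$. In particular $V_0\ge0$. By Proposition \ref{prop real}(b),
\begin{equation}\label{e top}
A_2^{-1}|z|^\alpha\le V_0\le A_2|z|^\alpha\qquad\text{for }|z|\le1 .
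\end{equation}

By symmetry in $\xi$, there is a subgradient $(0,q_T)\in\partial\hat U_T(0)$. By (\ref{e top}), $\partial\hat V_0(0)=\{0\}$, so $q_T=o(S)$. Put
\[
\ell_T(y)=U_T(0)+q_T\cdot y,\qquad U=U_T-\ell_T .
\]
Then $U\ge0=U(0)$, and $T^{-\alpha}U(T\,\cdot)\to V_0$.

\emph{Step 2. Propagation to a fixed scale.} Let $A=2\max(A_1,A_2)$. Let $R_T$ be the smallest $R\ge1$ such that
\begin{equation}\label{e two}
A^{-1}|z|^\alpha\le U\le A|z|^\alpha\qquad\text{for }R\le|z|\le T .
\end{equation}
By (\ref{e top}), $R_T/T\to0$. By convexity and (\ref{e growth}),
\begin{equation}\label{e ends}
\begin{aligned}
0&\le U\le AR_T^\alpha&&\text{for }|z|\le R_T,\\
A^{-1}T^{\alpha-1}|z|&\le U\le CT^{\alpha-1}|z|&&\text{for }|z|\ge T .
\end{aligned}
\end{equation}
So (\ref{e hyp}) holds for every $R\in[R_T,T]$, with a fixed constant $A'$ in place of $A$.

Suppose that $R_T\to\infty$ along a sequence. Lemma \ref{lem limit}, applied with $R=R_T$, gives an admissible $V\ge0$ with $V(0)=0$ and $\mathcal M(V)=\mathbf 1_\Gamma\,dt\,dy$. It satisfies both inequalities in (\ref{e two}) for $|z|\ge1$. By minimality of $R_T$, one of them is an equality at some point with $|z|=1$. This contradicts Proposition \ref{prop real}(a), because $A\ge2A_1$.

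So $R_T\le C$. Apply Lemma \ref{lem improve} with $\delta=\frac12$ and a fixed large $R$. We get
\[
\tfrac12U(z)-C\le u_T-\ell_T(y)\le U(z).
\]
The proposition now follows from (\ref{e rho}), (\ref{e two}) and (\ref{e ends}).
\end{proof}

\subsection{High order estimate}
From now on we replace $u_T$ by $u_T-\ell_T(y)$. This does not change $\omega_T$.

\begin{prop}\label{prop c2}
For each $\epsilon>0$ there are $C_\epsilon$ and $T_\epsilon$ such that, for $T\ge T_\epsilon$,
\[
C_\epsilon^{-1}e^{-\epsilon\rho^\alpha}\omega\le\omega_T\le C_\epsilon e^{\epsilon\rho^\alpha}\omega\qquad\text{on }M .
\]
\end{prop}
\begin{proof}
Let $\Delta=\tr_{\omega_T}dd^c$. We have $\Ric(\omega_T)\ge-dd^c\psi_T$ with $dd^c\psi_T\ge0$. So the Chern--Lu inequality gives
\[
\Delta\log\tr_{\omega_T}\omega\ge-\Delta\psi_T-B\tr_{\omega_T}\omega,
\]
where $B\ge0$ depends only on the curvature of $\omega$. Put
\[
\Psi=\log\tr_{\omega_T}\omega+\psi_T+(B+1)\rho-\epsilon u_T .
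\]
Then $\Delta\Psi\ge\tr_{\omega_T}\omega-n\epsilon$. Let $T$ be large in terms of $\epsilon$. By Proposition \ref{prop linfty}, the function $\psi_T+(B+1)\rho-\epsilon u_T$ is at most $C_\epsilon$, and it tends to $-\infty$ at $X'\setminus M$. So $\Psi$ attains its maximum in $M$, and $\tr_{\omega_T}\omega\le n\epsilon$ there. Hence $\Psi\le C_\epsilon$, and
\[
\tr_{\omega_T}\omega\le C_\epsilon e^{\epsilon u_T}\le C_\epsilon e^{C\epsilon\rho^\alpha}.
\]
Since $\omega_T^n\le e^{C\rho}\omega^n$ and $\alpha>1$, both bounds follow after renaming $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{main thm}}\label{s proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
On each compact subset of $M$ we have $\mu_T=\mu$ for large $T$. By Propositions \ref{prop linfty} and \ref{prop c2}, the complex Evans--Krylov estimate and Schauder theory, a subsequence of $u_T$ converges in $C^\infty_{\rm loc}(M)$. After adding a constant, the limit $u\ge1$ satisfies
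\begin{equation}\label{e sol}
(dd^cu)^n=\mu,\qquad u\approx\rho^\alpha,\qquad C_\epsilon^{-1}e^{-\epsilon\rho^\alpha}\omega\le dd^cu\le C_\epsilon e^{\epsilon\rho^\alpha}\omega
\end{equation}
for every $\epsilon>0$. The Ricci bound is (\ref{e mu}).

As in \cite{LL}, completeness will follow from a gradient bound for $\sqrt u$. We prove this bound by a maximum principle in the style of B{\l}ocki \cite{Bl}. Let $Q=|\partial u|^2$, measured with $dd^cu$. We claim that
\begin{equation}\label{e grad}
Q\le(n+2)u .
\end{equation}

First we need a rough bound. For $m\in M$, the $\omega$-ball of radius $e^{-C\rho(m)}$ about $m$ lies in $M$, and $\rho$ varies by at most $1$ on it. Apply the interior gradient estimate for $\Delta_\omega$ on this ball, and use (\ref{e sol}). We get $Q\le C_\epsilon e^{\epsilon u}$ for every $\epsilon>0$. So, for every $\epsilon>0$, the function $Qu^{-1}e^{-\epsilon u}$ tends to $0$ at infinity and has a positive maximum.

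At the maximum, take normal coordinates for $dd^cu$, and put $b=u^{-1}+\epsilon$. Then $Q_i=bQu_i$. On the other hand $Q_i=\sum_ju_{ij}u_{\bar j}+u_i$. So $\sum_ju_{ij}u_{\bar j}=(bQ-1)u_i$, which gives $\sum|u_{ij}|^2\ge(bQ-1)^2$. Since $\Delta u=n$ and $\Ric\ge0$, the Bochner formula gives $\Delta Q\ge\sum|u_{ij}|^2$. Therefore
\[
\Delta\log Q\ge\frac{(bQ-1)^2}{Q}-b^2Q\ge-2b,
\]
and
\[
0\ge\Delta(\log Q-\log u-\epsilon u)\ge\frac{Q}{u^2}-(n+2)b .
\]
So at the maximum,
\[
Qu^{-1}e^{-\epsilon u}\le(n+2)(1+\epsilon u)e^{-\epsilon u}\le n+2 .
\]
Letting $\epsilon\to0$ proves (\ref{e grad}).

By (\ref{e grad}), the proper function $\sqrt u$ is Lipschitz for the metric $dd^cu$. So this metric is complete. Moreover, a ball of large radius $R$ about a fixed point lies in $\{\rho\le CR^{2/\alpha}\}$. By (\ref{e tail}) its volume is at most $CR^{2(r+1)/\alpha}$, as asserted.
\end{proof}

\section{Applications}\label{s app}

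\begin{proof}[Proof of Theorem \ref{thm all}]
By Theorem \ref{main thm} we may assume $r=n-1$. Then $k=n$, the stratum $Z$ is a point, and the classes of the $D_i$ are positive multiples of each other. The curve $\bigcap_{i\ne j}D_i$ has intersection number $1$ with $D_j$. So each $D_i$ is numerically a positive integer multiple of each $D_j$. Hence all the $D_i$ are linearly equivalent to one divisor $L$, and $L^n=1$.

For $j\notin I$, the restriction $H^0(D_I,L)\to H^0(D_{I\cup\{j\}},L)$ is surjective, because $H^1(D_I,\OO)=0$. Here $D_\emptyset=X$. So some $s\in H^0(X,L)$ does not vanish at $Z$. Then
\[
[s:s_1:\dots:s_n]:X\to\mathbb P^n
\]
is a morphism of degree one. The set $M$ is the preimage of the complement of $n$ coordinate hyperplanes, and this complement is $\C\times(\C^*)^{n-1}$. A proper birational morphism between smooth affine varieties is an isomorphism. So $M\cong\C\times(\C^*)^{n-1}$, which has a complete flat K\"ahler metric.
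\end{proof}

\begin{proof}[Proof of Corollary \ref{cor pn}]
The pair $(\mathbb P^n,D)$ is log Fano, and its complement is affine with $b_1=k-1$. By assumption $k\le n-1$. So Theorem \ref{main thm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sym}]
Let $H$ be the normalizer of $G^\sigma$. Then $G/G^\sigma\to G/H$ is a finite covering, and $G/H$ is affine, of dimension at least two, with finite fundamental group. Let $X$ be the wonderful compactification of $G/H$ constructed by De Concini--Procesi \cite{DP}. It is smooth and projective, and its boundary $D$ has simple normal crossings.

The divisor $-(K_X+D)$ is linearly equivalent to a combination of all the colors of $X$ with positive coefficients \cite{Br2}. On a wonderful variety, every such combination is ample \cite{Br1}. So Theorem \ref{main thm} applies to $G/H$, and we pull the metric back to $G/G^\sigma$. A semisimple group $G$ is the symmetric space of $G\times G$ for the involution that exchanges the factors.
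\end{proof}

\end{document}
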